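\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\gr}{\operatorname{Gr}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title{Characterizations of transversal intersections\\ of Lipschitz manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The level sets of Lipschitz quotient maps (globally metrically regular Lipschitz maps) from $\R^n$ to $\R^m$ are determined for $3\le m\le n$. They are exactly the nonempty closed sets satisfying a John condition with centre at infinity. This condition is shown to be equivalent to a slope condition, and to the property that every Lipschitz map on the set extends to a Lipschitz quotient. A complete local description of the transversal intersections of a Lipschitz graph with its base space follows. Even in complementary dimensions, such an intersection may be a hyperplane of the base, or may have Hausdorff dimension arbitrarily close to $n$.
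\end{abstract}

\section{Introduction}

In differential topology, transversality serves first of all to describe an intersection: transversal submanifolds meet in a submanifold of the expected dimension. Variational analysis extends the notion to closed sets by turning it into a metric estimate that survives small translations (see \cite{Ioffe}). Several weaker properties are also in use, namely tangential transversality, intrinsic transversality \cite{DIL} and subtransversality. Their hierarchy and their primal and slope characterizations are given in \cite{ABR}. These results tell us when an intersection is stable. They do not tell us what a stable intersection looks like.

The basic case of this question concerns the graph of a Lipschitz map $f:\R^n\to\R^m$ and the subspace $\R^n\times\{0\}$. Their intersection is the zero set of $f$, and their transversality is the metric regularity of $f$. Lipschitz maps that are globally metrically regular are called \emph{Lipschitz quotients}. Their systematic study was begun by Bates, Johnson, Lindenstrauss, Preiss and Schechtman \cite{BJLPS}, and they also appear in \cite{Gromov}.

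The following is known about their level sets. A Lipschitz quotient of the plane is the composition of a homeomorphism and a complex polynomial, so its level sets are finite \cite{JLPS}. The case $m=1$ is studied in \cite{Ran}. For $m=n$, Fusek \cite{Fusek} proved that the level sets are discrete if $f$ is directionally differentiable. The discrete Lipschitz quotients are the maps of bounded length distortion (see \cite{Luisto}). It was conjectured in \cite{BJLPS} that discreteness holds whenever $m=n$, and the question is recorded as open for $n\ge3$ in \cite{Ran,DK}. The closest result to ours is an example of Cs\"ornyei \cite{Cs}: a Lipschitz quotient from $\R^3$ to $\R^2$ with a level set that contains a plane.

We determine all level sets when $3\le m\le n$. Say that a closed set $E$ satisfies the \emph{John condition} if from every point one can travel to infinity with speed at most one, while the distance to $E$ stays above a fixed multiple of the elapsed time. The main result (Theorem \ref{main}) states that, for nonempty closed $E\subset\R^n$,
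\[
\parbox{9em}{\centering $E$ is a level set of a Lipschitz quotient}
\iff
\parbox{11em}{\centering every Lipschitz map on $E$ extends to a Lipschitz quotient}
\iff
\parbox{7em}{\centering $E$ satisfies the John condition.}
\]
The answer does not depend on $m$, so the expected dimension $n-m$ plays no role. In particular, for $m=n\ge3$ the level sets may be non-discrete, connected of codimension one, or of Hausdorff dimension arbitrarily close to $n$. The description fails for $m\le 2$, and we do not characterize the level sets in that range.

The necessity of the John condition is a short slope argument. For the sufficiency we start from a piecewise linear map which fails to be open only along folds. Additional sheets, covering the missing side, are then brought close to each fold by moving branch sets along arcs. These sheets have folds of their own, so we arrange them in families in which no fold is outermost. The procedure is repeated at all scales, and the constants stay bounded because every new fold is returned to one standard position.

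The construction has several precedents. The treatment of negatively oriented simplices adapts a device of Alexander \cite{Alex}. Non-discrete light open maps, without metric estimates, were constructed by Wilson and Walsh \cite{Wilson,Walsh}. Interlaced sheets with bounded geometry are central to the work of Rickman and of Drasin and Pankka \cite{Rickman,DP}. We use no theorem from these five papers.

Section 2 collects definitions and standard facts. The necessary condition is obtained in Section 3. Section 4 contains the main technical result, which supplies folds with sheets. In Section 5 it is turned into a rule that can be iterated. The characterizations are proved in Section 6. Section 7 returns to transversality and discusses examples.

\section{Preliminaries}

We assume $n\ge3$ and use the maximum norm $|\cdot|$, so that balls are cubes. The choice of norm affects only the constants. The letter $C$ denotes constants which may change from line to line. The slope of a continuous function $u$ is
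\[
|\nabla u|(x)=\limsup_{z\to x}\frac{\max\{u(x)-u(z),0\}}{|x-z|}.
\]

\begin{definition}
A Lipschitz map $f:\R^n\to\R^m$ is \emph{metrically regular at} $\bar x$ if, for some $K$,
\begin{equation}\label{reg}
d(x,f^{-1}(y))\le K|f(x)-y|
\end{equation}
for all $x$ near $\bar x$ and $y$ near $f(\bar x)$. It is a \emph{Lipschitz quotient} if \eqref{reg} holds for all $x$ and $y$.
\end{definition}

Closed sets $A$ and $B$ are \emph{transversal} at $\bar z\in A\cap B$ if, for some $K$,
\[
d(z,A\cap(B+b))\le K\big(d(z,A)+d(z,B+b)\big)
\]
for all $z$ near $\bar z$ and all small $b$ (see \cite{Ioffe,ABR}).

\begin{proposition}\label{graph}
Let $f$ be Lipschitz and $f(\bar x)=0$. The sets $A=\gr f$ and $B=\R^n\times\{0\}$ are transversal at $(\bar x,0)$ if and only if $f$ is metrically regular at $\bar x$.
\end{proposition}

\begin{proof}
For $z=(x,f(x))$ and $b=(b',y)$ we have $d(z,B+b)=|f(x)-y|$ and
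\[
d(z,A\cap(B+b))=\max\{d(x,f^{-1}(y)),|f(x)-y|\}.
\]
This proves the equivalence for $z\in A$. A general $z$ can be replaced by a nearest point of $A$ at the cost of a larger constant.
\end{proof}

\begin{definition}
A nonempty closed set $E\subset\R^n$ satisfies the \emph{John condition} if there is $\kappa\in(0,1]$ such that every $x\in\R^n$ is the initial point of a $1$-Lipschitz curve $\xi:[0,\infty)\to\R^n$ with
\begin{equation}\label{john}
d(\xi(t),E)\ge\kappa t\quad\text{for all }t.
\end{equation}
\end{definition}

Since also $d(\xi(t),E)\ge d(x,E)-t$, such a curve stays at distance at least $\kappa\,d(x,E)/2$ from $E$.

\medskip
We next recall some piecewise linear (PL) topology, for which we refer to \cite{RS}. All triangulations are locally finite. A PL map between $n$-dimensional sets is \emph{nondegenerate} if its affine pieces are invertible. If the Jacobian of such a map has constant sign on an open set, then the map is open there, because its local degrees are nonzero. Moreover, it is a local homeomorphism off a polyhedron of dimension at most $n-2$. Points of local homeomorphism are called \emph{regular}. Near a \emph{simple branch point} the map is PL equivalent to the double cover of a ball branched along a flat $(n-2)$-ball.

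We use three standard facts.
\begin{itemize}
\item \emph{General position.} As $n\ge3$, finitely many paths can be perturbed to disjoint PL arcs which miss a given polyhedron of dimension at most $n-2$.
\item \emph{The disc theorem.} Two equally oriented PL embeddings of an $n$-ball in a connected open set $V\subset\R^n$ differ by a PL homeomorphism with compact support in $V$.
\item \emph{Newman's theorem.} If a PL $n$-ball inside another one meets the boundary of the latter exactly in a common boundary $(n-1)$-ball, then the closure of its complement is a PL $n$-ball.
\end{itemize}

\begin{lemma}\label{disc}
Let $L\subset\R^n$ and $D$ be PL $n$-balls, and let $\Delta\subset\partial D$ be an $(n-1)$-ball. Let $i_0,i_1:D\to\R^n$ be PL embeddings which agree near $\Delta$ and satisfy $i_0^{-1}(L)=i_1^{-1}(L)=\Delta$. Then $k\circ i_0=i_1$ for a PL homeomorphism $k$ which is the identity on $L$ and outside a prescribed neighbourhood of $i_0(D)\cup i_1(D)$.
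\end{lemma}

\begin{proof}
Take an embedding $r:D\to D$ which fixes $\Delta$, with $r^{-1}(\Delta)=\Delta$, whose image lies in the set where $i_0=i_1$. A regular neighbourhood $N$ of $i_0(D)$ in $\R^n\setminus\inte L$ is a ball. Both $i_0(D)$ and $i_0r(D)$ meet $\partial N$ exactly in $i_0(\Delta)$, so the closures of their complements in $N$ are balls. Therefore the map equal to $i_0ri_0^{-1}$ on $i_0(D)$ and to the identity on $\partial N$ extends over $N$ by coning. Do the same for $i_1$, and use $i_0r=i_1r$.
\end{proof}

We shall make infinitely many PL choices with uniform constants, as follows. Let $X\subset\R^n$ be open and let $\delta:X\to(0,\infty)$ be $1$-Lipschitz with $\delta\le d(\cdot,\R^n\setminus X)$. For a small $\eta>0$, the \emph{Whitney cubes} are the maximal dyadic cubes $Q\subset X$ whose side $\rho_Q$ is at most $\eta\min_Q\delta$. Then $\rho_Q$ is comparable to $\eta\delta$ on $Q$. The centre of $Q$ is denoted by $x_Q$. A \emph{step} is a passage from a Whitney cube to one touching it.

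Fix a continuous map $h:X\to\R^n$. To \emph{normalize at} $Q$ means to use the coordinates $(x-x_Q)/\rho_Q$ in the source and $(y-h(x_Q))/\rho_Q$ in the target.

\begin{definition}
A collection of maps, polyhedra and labels, given on $X$ or attached to Whitney cubes, has \emph{finite type} if the following holds for every $k$. The parts of the collection within $k$ steps of $Q$, normalized at $Q$, form only finitely many configurations as $Q$ varies. If $X$ depends on a parameter, we require finitely many configurations altogether.
\end{definition}

\begin{lemma}\label{colour}
Let a collection of finite type be given. Suppose that at each $Q$ a choice or a modification has to be made within $k$ steps of $Q$. Suppose that its requirements involve only the configuration within $k$ steps, and can be met whatever has already been done at other cubes. Then all of them can be met so that the result has finite type.
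\end{lemma}

\begin{proof}
Colour the cubes with finitely many colours so that cubes of the same colour are more than $2k+2$ steps apart. Treat one colour at a time, making the same normalized choice for equal normalized configurations. Each of these finitely many rounds preserves finite type.
\end{proof}

\emph{All local choices below are made by this lemma.} Thus a positive distance determined by a local configuration is bounded below by a fixed multiple of $\rho_Q$.

A nondegenerate PL map $h'$ of finite type is locally Lipschitz with a uniform constant, and $|h'-h|\le C\delta$. If the Jacobian of $h'$ has constant sign near $z$, then for every unit vector $v$ and all small $t>0$
\begin{equation}\label{open}
\text{there is $z'$ with }\ h'(z')=h'(z)+tv\ \text{ and }\ |z'-z|\le Ct .
\end{equation}
Indeed, by openness the image of some simplex containing $z$ contains a short segment in the direction $v$, and there are only finitely many linear parts.

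\section{Slope and primal necessary conditions}

\begin{lemma}\label{ascent}
Let $u$ be Lipschitz and let $|\nabla(-u)|\ge1$ on the open ball with centre $x$ and radius $r\le\infty$. Then there is a $1$-Lipschitz curve $\xi$ on $[0,r)$ with $\xi(0)=x$ and $u(\xi(t))\ge u(x)+t/2$.
\end{lemma}

\begin{proof}
Let $\tau>0$ and $|z-x|+\tau<r$. Maximize $u$ over the compact set
\[
\{z':\ |z'-z|\le\tau,\ \ u(z')\ge u(z)+|z'-z|/2\}.
\]
By the slope condition and the triangle inequality, a maximizer satisfies $|z'-z|=\tau$. Starting from $x$ and repeating, we get a polygonal curve with steps of length $\tau$ that satisfies the required inequality at its vertices. Let $\tau\to0$ and apply the Arzel\`a--Ascoli theorem.
\end{proof}

\begin{proposition}\label{nec}
Let $E$ be nonempty and closed. Each of the following statements implies the next one.
\begin{enumerate}[(i)]
\item $E$ is contained in a level set of a Lipschitz quotient $f:\R^n\to\R^m$, for some $m\ge1$.
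\item There is a Lipschitz function $u\ge0$, vanishing on $E$, with $|\nabla(-u)|\ge1$ everywhere.
\item $E$ satisfies the John condition.
\end{enumerate}
\end{proposition}

\begin{proof}
Assume $f=0$ on $E$ and put $u=K|f|$. Given $x$ and $t>0$, choose $y$ with $|y-f(x)|=t$ and $|y|=|f(x)|+t$. By \eqref{reg} there is $x'$ with $f(x')=y$ and $|x'-x|\le Kt$. Since $u(x')=u(x)+Kt$, we obtain (ii). If $u$ is as in (ii), then $u\le C\,d(\cdot,E)$, and (iii) follows from Lemma \ref{ascent}.
\end{proof}

\section{Folds and their supply}

We begin with the models. For an integer $a\ge10$ let
\[
B_a=[-a,a]^n,\qquad Y_a=[-a-1,a+1]^n .
\]
We call $Y_a\setminus B_a$ the \emph{shell} and $\{a-1\le|y|\le a\}$ the \emph{collar}. Define $\varphi_a:Y_a\to B_a$ to be the identity on $B_a$, and for $|x|=a+t$ with $0\le t\le1$ put
\[
\varphi_a(x)_i=\operatorname{sgn}(x_i)\min\Big\{|x_i|,\ \frac{|x_i|+a-3t}{2}\Big\}.
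\]
This map is PL. It takes $\{|x|=a+t\}$ homeomorphically onto $\{|y|=a-t\}$, so it folds the shell onto the collar. Also $\varphi_{ab}(bx)=b\varphi_a(x)$ for $|x|\le a+1/b$.

A \emph{dock} is an integer point on a facet of $B_a$ at distance at least $5$ from the other facets. At a dock we use coordinates $(u,t)$, where $u\in\R^{n-1}$ runs along the facet and $t$ is the inward depth. Put
\begin{align*}
D&=\{|u|\le\tfrac14,\ \tfrac12\le t\le1\}, &
P&=\{|u|\le20,\ -39\le t\le1\},\\
O&=\{|u|\le\tfrac18,\ \tfrac34\le t\le1\}, &
\lambda&=\{u_1=0,\ |u|\le\tfrac1{16},\ \tfrac{13}{16}\le t\le1\}.
\end{align*}
The cube $P$ is the \emph{patch} of the dock. The sets $D$ of different docks are disjoint. Each cube of radius $1$ centred on $\partial B_a$ lies in a patch.

Cut disjoint copies of $D$ and $P$ along the slit $\lambda$ and reglue them crosswise. We get a space $Z$ with a projection $\pi:Z\to\R^n$. Over $O$ this is the double cover branched along the unknotted $(n-2)$-ball $\beta_0=\overline{\partial\lambda\setminus\{t=1\}}$, and this cover is a ball. The balls $\overline{D\setminus O}$ and $\overline{P\setminus O}$ are attached to it along disjoint boundary $(n-1)$-balls. Hence there is a PL homeomorphism $\theta:D\to Z$ equal to the identity on $\overline{D\setminus O}$. We fix one, perturbing its vertices so that they are rational.

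Define $w_a:Y_a\to\R^n$ by $w_a=\pi\theta\varphi_a$ on the parts of the shell lying over the sets $D$, and by $w_a=\varphi_a$ elsewhere. The shell now consists of a \emph{collar sheet} and of one \emph{patch sheet} for each dock, joined through the slits. The Jacobian of $w_a$ has constant sign on the shell.

\begin{definition}
A \emph{plain block} of a map $h:X\to\R^n$ is a pair $(e,\psi)$ with $h\circ e=\psi\circ\varphi_a$. Here $e:Y_a\to X$ is a PL embedding and $\psi$ is a PL homeomorphism of $\R^n$, affine outside a compact set. If instead $h\circ e=\psi\circ w_a$, the block is \emph{supplied}. The sets $e(B_a)$ and $e(\partial B_a)$ are its \emph{back} and its \emph{fold}. The \emph{$b$-refinement} of a plain block is the plain block $(e(\cdot/b),\psi(\cdot/b))$, defined on $Y_{ab}$.
\end{definition}

When speaking of the position of a block we mean the set $e(Y_a)$. The next lemma brings a distant sheet to a dock without creating a fold.

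\begin{lemma}\label{transfer}
Let $(e,\psi)$ be a plain block of a nondegenerate PL map $h$. Fix a dock, and let $\tilde D$ be the part of the shell of the block lying over $\psi(D)$. Let $T$ be a ball disjoint from the block and mapped homeomorphically onto $\psi(P)$. Assume that $T\cup\tilde D$ consists of regular points.

Let $\ell$ be a PL arc meeting $\psi(P)$ only at its end point $\psi(0,1)$. Suppose that $\ell$ has two lifts starting at the same simple branch point, which are otherwise disjoint and regular. Suppose that they end in $T$ and in $\tilde D$, and that the latter end point is their only point in the block.

Let $N$ be a neighbourhood of the union of $T$, $\tilde D$ and the two lifts. Then $h$ can be changed on a compact subset of $N$, leaving it unchanged on $e(Y_a)\setminus\tilde D$, to a nondegenerate PL map $h'$ with
\[
h'\circ e=\psi\circ w_a\ \text{ on }e^{-1}(\tilde D),\qquad h'(N)\subset h(N).
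\]
The sign of the Jacobian does not change.
\end{lemma}

\begin{proof}
We may assume that $\psi$ is the identity. Let $V$ be the ball formed by $O$ and a thin regular neighbourhood, outside $P$, of the union of $\ell$ and the top face of $O$. Thus $V\cap P=O$. Following the two lifts, we find a set $\tilde V\subset N$ which $h$ maps onto $V$ as a double cover. It is branched along a small flat $(n-2)$-ball $\beta$ through the initial point of $\ell$. It meets $T$ and the block only in the two lifts of $O$.

Join $\lambda$ to $\beta$ by a thin flat band along $\ell$, and push $\beta$ across the $(n-1)$-ball formed by the band and $\lambda$. This finger move gives a PL homeomorphism $\omega$ of $V$, equal to the identity on $\partial V$, with $\omega(\beta)\cap O=\beta_0$. Put $h_1=\omega\circ h$ on $\tilde V$ and $h_1=h$ elsewhere. The set
\[
(\tilde D\setminus\tilde V)\ \cup\ (T\setminus\tilde V)\ \cup\ \big(\tilde V\cap h_1^{-1}(O)\big)
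\]
is a copy of $Z$. More precisely, it is the image of an embedding $j$ of $Z$ with $h_1\circ j=\pi$. On $\overline{D\setminus O}$ this embedding agrees with $i_0=(h|_{\tilde D})^{-1}$.

Apply Lemma \ref{disc} to $i_0$ and $i_1=j\circ\theta$, with $L=\overline{e(Y_a)\setminus\tilde D}$ and $\Delta=\overline{\partial D\setminus\{t=1\}}$. If $k$ is the resulting homeomorphism, then $h'=h_1\circ k$ is as required.
\end{proof}

Now let $h:X\to\R^n$ be a nondegenerate PL map with a locally finite family of disjoint plain blocks. Let $X^+$ be the complement of their backs, and assume that the Jacobian of $h$ has constant sign on $X^+$.

\begin{definition}\label{linked}
A \emph{reservoir} $s$ is attached to a Whitney cube $Q_s$ and consists of two objects. The first is a ball $R_s=\psi_s(B_{10})$, where $\psi_s$ is a chart as above. The second is an arc $\gamma_s\subset X^+$ of regular points which $h$ maps injectively into $\inte R_s$.

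A family of reservoirs is \emph{linked} if the following two conditions hold.
\begin{enumerate}[(L1)]
\item For each point $x$ of a fold there is a reservoir $s$ with $h(x)\in\inte R_s\setminus h(\gamma_s)$, and a path from $\gamma_s$ to $x$. The path lies in $X^+$ except for its end point, and its image lies in $\inte R_s$.
\item For each reservoir $c$ and each $y\in\partial R_c$ there is a reservoir $s$ with $y\in\inte R_s\setminus h(\gamma_s)$, and there are two paths. The first runs in $X^+$ from $\gamma_s$ to a point $z\in\gamma_c$ and has image in $\inte R_s$. The second runs in $R_c\cap\inte R_s$ from $h(z)$ to $y$.
\end{enumerate}
We also require that, for a fixed $k$, the arc $\gamma_s$ and these paths in $X$ stay within $k$ steps of $Q_s$.
\end{definition}

For a block with large $a$, finite type will refer to the restrictions of $e$ and $\psi$ to unit lattice cubes. The following is our main technical result. It is essential that $M$ does not depend on $b$.

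\begin{proposition}\label{supply}
Let $h$, its plain blocks and a linked family of reservoirs have finite type. For every sufficiently small $\varepsilon>0$ there are integers $M$ and $b_0$ with the following property. For each integer $b\ge b_0$ there is a nondegenerate PL map $h':X\to\R^n$ of finite type with a family of disjoint supplied blocks, also of finite type. The family consists of
\begin{enumerate}[(i)]
\item the $b$-refinements of the given blocks;
\item for each reservoir $s$, $M$ blocks with $a=10b$ lying within $k+1$ steps of $Q_s$, whose target charts are $y\mapsto\psi_s\big((1+i\varepsilon/M)y/b\big)$, $i=1,\dots,M$.
\end{enumerate}
The Jacobian of $h'$ has constant sign outside the backs, and
\[
h'(X)\subset h(X)\cup\bigcup_s\psi_s\big((1+\varepsilon)B_{10}\big).
\]
\end{proposition}

\begin{proof}
Below, $\rho$ is the side of a Whitney cube near the objects considered. ``Nearby'' means within a sufficiently large fixed number of steps. Steps 1--4 do not involve the choice of $b$.

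\smallskip
\emph{Step 1: stations.} For a reservoir $c$ and $y\in\partial R_c$, take $s$ and the paths from (L2). In the coordinates $\psi_c$, choose an open cube $G$ centred at $y$, of radius less than $1/2$, whose closure lies in $\inte R_s\setminus h(\gamma_s)$. For a point $x$ on the fold of a given block do the same with (L1) and $y=h(x)$. In this case take $G$ so small that its lift to the shell has positive distance from all the arcs $\gamma_s$. We call $G$ a \emph{station served by} $s$.

By compactness we can select finitely many stations at each Whitney cube so that the concentric cubes $\frac12G$ cover the respective sets $\partial R_c$ and $\psi(\partial B_a)$. Let $\varepsilon<1/10$ be so small that the cubes $\frac23G$ of the reservoir $c$ cover $\psi_c((1+\varepsilon')\partial B_{10})$ for all $\varepsilon'\in[0,\varepsilon]$.

\smallskip
\emph{Step 2: the number $M$.} The patches of the blocks in (i) and (ii) will have diameter at most $C\rho/b$. The constant depends only on the given charts. Fix $K_0$ so large that the following holds in the coordinates of each nearby chart. Patches at mutual distance more than $K_0\rho/b$ can be enclosed in pairwise disjoint closed cubes of size $O(1/b)$, each lying in the $K_0\rho/(3b)$-neighbourhood of its patch.

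One block has a bounded number of patches within distance $K_0\rho/b$ of a given patch. Also, the number of reservoirs and given blocks having a station served by a fixed $s$ is bounded. Let $N_0$ be the product of these two bounds, and put $M=N_0+3$. These numbers depend neither on $\varepsilon$ nor on $b$.

\smallskip
\emph{Step 3: copies and leads.} Replace each reservoir $c$ by $M$ \emph{copies} $p=(c,i)$, with
\[
R_p=\psi_c\big((1+i\varepsilon/M)B_{10}\big)
\]
and with arcs $\gamma_p$ very close to $\gamma_c$. By general position, the arcs of nearby copies have disjoint images. The copies and the given blocks are called \emph{clients}. A copy inherits the stations of its reservoir. For a station $G$ of a client $p$, put
\[
\Gamma=G\cap\inte R_p\setminus R_c\quad\text{if $p=(c,i)$},\qquad
\Gamma=G\cap\psi(\inte B_a)\quad\text{if $p$ is a given block}.
\]

Let $G$ be served by $s$. For each copy $q$ of $s$ we choose an arc in $\inte R_s$ from $h(\gamma_q)$ to a point of $\Gamma$, called a \emph{lead}. If $p$ is a given block, it is the image of the path in (L1), stopped in the lift of $\Gamma$. If $p$ is a copy, it is the image of a path from $\gamma_q$ to $\gamma_p$, followed by the second path in (L2) and by a short continuation into $\Gamma$. In this case $q\ne p$, since the centre of $G$ lies in $\partial R_c\cap\inte R_s$.

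We put these paths in general position. Then nearby leads are disjoint arcs, and the paths in $X^+$ consist of regular points. They meet the arcs of the copies, and the leads meet $h(\gamma_q)$ and $h(\gamma_p)$, only at the points just described.

\smallskip
\emph{Step 4: attaching the copies.} For each copy $p$, form a sphere by gluing two copies of $R_p$ along their boundaries. Call the two halves the \emph{front} $A_p$ and the \emph{back}. Take a thin flat $(n-1)$-dimensional band having $h(\gamma_p)$ in its boundary. Cut $X$ and $A_p$ along the lifts of this band and reglue them crosswise.

This is a connected sum with a sphere. The new space is therefore PL homeomorphic to $X$, by a homeomorphism which is the identity outside a small ball neighbourhood of $\gamma_p$. We choose these neighbourhoods disjoint and identify the new space with $X$. The projections of the pieces define a map $h_0$. Its Jacobian has constant sign outside the old and the new backs. The boundary of each band consists of simple branch points.

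Choose the bands so thin and so placed that the paths of Step 3 meet them only at the described points. A lead from $q$ to $p$ then has two lifts starting at a simple branch point. One runs in $A_q$. The other runs in the old part of $X$ and, if $p$ is a copy, passes at a point of $\gamma_p$ into $A_p$. A small perturbation makes it miss the branch set there. Both lifts are now regular except at their common initial point, and nearby leads remain disjoint.

For large $b$, the back of a copy together with a thin collar in its front is a plain block of $h_0$ with the chart in (ii). The refinements in (i) are plain blocks of $h_0$ as well. All these blocks are disjoint from each other, from the bands and from the lifts of the leads.

\smallskip
\emph{Step 5: distributing the patches.} For large $b$, each patch of a client lies in one of its stations $G$. Fix such a station, and let it be served by $s$. We assign the patch to a copy $q$ of $s$ subject to two conditions:
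\begin{itemize}
\item two patches assigned to $q$ are more than $K_0\rho/b$ apart;
\item a patch assigned to $q$ is more than $K_0\rho/b$ away from every lead having a lift that enters $A_q$.
\end{itemize}
This can be done greedily. The boundaries $\partial R_p$ of different copies of one reservoir are disjoint. So for large $b$, at most one of these copies has patches near the given patch. The first condition therefore excludes at most $N_0$ copies of $s$. Nearby leads are disjoint compact sets, so at most one is close to the patch. The second condition therefore excludes at most two more copies.

Lift each patch to the front $A_q$ to which it is assigned. The lifted patches are disjoint and lie over $\inte R_s$. They miss the blocks, the bands and the lifts of the leads.

\smallskip
\emph{Step 6: the transfer.} Consider a patch of a client $p$, lying in the station $G$ and assigned to $q$. Remove from $\Gamma$ the collar of the block of $p$. In the coordinates of $p$, what remains is a connected union of at most $n$ open boxes. Their sides and overlaps stay bounded below as $b\to\infty$. This set misses our patch, and the centre of the top face of the patch lies on its boundary.

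Remove also the disjoint cubes of size $O(1/b)$ enclosing the other patches assigned to $q$. The set stays connected, because a box cannot be disconnected by disjoint closed cubes smaller than its sides. The removed cubes contain neither the end of the lead nor the centre of the top face.

We can thus continue the lead from $q$ to $G$ inside this set up to that centre. The lift of the continuation to $A_q$ misses the band, by the choice of $G$, and misses the other lifted patches. If $p=(c,i)$, its lift to $A_p$ lies outside $R_c$. Hence it misses the band of $p$ and the patches assigned to $p$. If $p$ is a given block, it lifts to the unmodified part of the shell.

Perturb the resulting paths, and move their initial points slightly along the branch sets. We get one arc for each patch, satisfying the hypotheses of Lemma \ref{transfer}, with lifts belonging to different patches disjoint. Apply that lemma in pairwise disjoint neighbourhoods, each meeting only the block being supplied. Every dock is treated, so all blocks become supplied. The statements on the Jacobian and on the image follow from Step 4 and Lemma \ref{transfer}. All choices were local, so finite type follows from Lemma \ref{colour}.
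\end{proof}

\section{Refinement of a block}

We now apply Proposition \ref{supply} to the model $w_a$ itself. To prevent distortion from accumulating, the new blocks must be similar copies of the models, with the same ratio in the source and in the target. We make room for them by stretching the shell.

For an integer $H\ge1$ let $\sigma$ act on each coordinate by the continuous function which is the identity on $[-a,a]$ and has slope $H$ outside. Put
\[
\hat Y_a=\sigma(Y_a)=[-a-H,a+H]^n,\qquad W_a=w_a\circ\sigma^{-1}.
\]
A \emph{standard block} of a map $F$ is a pair of similarities $S,S'$ with the same ratio such that $F\circ S=S'\circ W_{a'}$ on $\hat Y_{a'}$, for some $a'\ge100$.

\begin{proposition}\label{refine}
There are $H$ and $C$ such that for each $a\ge100$ there is a $C$-Lipschitz map $F_a:\hat Y_a\to\R^n$ with the following properties.
\begin{enumerate}[(a)]
\item $F_a=W_a$ on $B_a\cup\partial\hat Y_a$, and $F_a(\hat Y_a)\subset W_a(\hat Y_a)$.
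\item The interior of $\hat Y_a$ contains a locally finite family of disjoint standard blocks of $F_a$ with ratios at most $1/2$. One of them has back $B_a$. At every interior point not on the fold of one of these blocks, $F_a$ satisfies \eqref{open}.
\item For each $z\in\inte\hat Y_a\setminus B_a$ there is a point $z'$ in the back of one of these blocks with $F_a(z')=W_a(z)$ and $|z'-z|\le C\,d(z,\partial\hat Y_a)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $X=\inte Y_a$, $\delta=\min\{1,d(\cdot,\partial Y_a)\}$ and $h=w_a$. The only plain block is given by $e(x)=\psi(x)=x/2$ on $Y_{2a}$. Thus $X^+$ is the open shell.

These data have finite type, uniformly in $a$. Indeed, on unit cubes $h$ is affine on the cells cut out by hyperplanes with integer equations. Up to lattice translations, these equations and the linear parts of $h$ belong to a finite list. After normalization at a dyadic cube the constant terms lie in $\frac12\mathbb Z$, and only boundedly many values give hyperplanes passing nearby.

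A connected set $V$ of diameter at most $1$ meets a bounded number of these cells. Adding the diameters of the pieces gives
\begin{equation}\label{diam}
\operatorname{diam}V\le C\operatorname{diam}h(V).
\end{equation}

\smallskip
\emph{Step 1: reservoirs.} Each reservoir $s$ will be a cube $R_s$ of radius $r_s$, with $\psi_s$ a similarity. It comes with a connected open set $V_s\subset X^+$ such that $h(V_s)\subset\inte R_s$. Write $R_s^\circ$ for the concentric cube of radius $\frac{19}{20}r_s$. There are two kinds.

For each Whitney cube $Q$ containing a point with $|x|\ge a+\frac14$, take $R_s$ centred at $h(x_Q)$ with $r_s=C_1\rho_Q$. Here $C_1$ is twice the Lipschitz constant of $h$. Let $V_s$ be the component of $h^{-1}(\inte R_s)$ containing $Q$. By \eqref{diam}, for small $\eta$ it has diameter at most $C\rho_Q$ and is relatively compact in $X^+$. The same is true for the doubled cube $2R_s$. So $h$ is proper and open on these components. It follows that $2R_s\subset h(Y_a)$, and that arcs in general position in $\inte R_s$ lift to $V_s$.

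For each dock take
\[
R_s=\{|u|\le10,\ \tfrac78-20\le t\le\tfrac78\}\subset\inte P .
\]
Let $V_s$ consist of the points over $\inte R_s$ in the patch sheet of the dock and in the open collar sheet, with the other slits removed. It is connected, since the two parts are joined through the lower end of $\lambda$. It stays a fixed distance away from $\partial Y_a$. Arcs in $\inte R_s\setminus\lambda$ lift to the patch sheet.

Each $V_s$ meets a bounded number of Whitney cubes, with sides comparable to $r_s$. In particular, $r_s$ and $r_c$ are comparable if $V_s$ meets $V_c$. Moreover,
\begin{equation}\label{cover}
\text{each $z\in X^+$ lies in some $V_s$ such that $\{y:|y-h(z)|\le r_s/100\}\subset R_s^\circ$.}
\end{equation}
If $|z|\ge a+\frac14$, take the reservoir of a Whitney cube containing $z$. Otherwise $h(z)$ has depth less than $\frac14$ below some facet. Take a dock on that facet for which $|u|\le5$ at $h(z)$, and note that $R_s^\circ$ reaches the depth $\frac38$.

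For a small $\tau>0$, let $\gamma_s\subset V_s$ be a lift of an arc in general position in $\inte R_s\setminus R_s^\circ$ which passes within $\tau r_s$ of every point of $\partial R_s$.

The family is linked. For (L1), take a dock on a facet containing $x$ with $|u|\le5$ at $x$, and use a path in $V_s$. For (L2), given $y\in\partial R_c$, choose $z\in\gamma_c$ with $|h(z)-y|\le\tau r_c$, and choose $s$ by \eqref{cover}. If $\tau$ is small, the segment from $h(z)$ to $y$ lies in $R_c\cap R_s^\circ$. Join $\gamma_s$ to $z$ inside $V_s$.

Proposition \ref{supply} now provides $M$ and, for each large $b$, a map $h'$. Its image is contained in $w_a(Y_a)$. After composition with $\sigma^{-1}$, the refinement of the given block is standard with ratio $1/(2b)$, because $\sigma$ commutes with the corresponding dilation. It remains to move the other blocks, which we call \emph{new}.

\smallskip
\emph{Step 2: room.} To each reservoir assign a box $\Pi_s\subset X\cap\{|x|>a+\frac18\}$, within a bounded number of steps of $Q_s$. For the first kind, take the cube of radius $6r_s$ centred at a point of $Q$ with $|x|\ge a+\frac14$. It fits if $\eta$ was chosen small. For the second kind, take the points at heights between $\frac14$ and $\frac34$ outside a cube of side $80$ in the facet, near the dock.

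The map $\sigma$ shrinks no side of $\Pi_s$ and multiplies one side by $H$. So for large $H$ the box $\sigma(\Pi_s)$ contains at least $H/200$ disjoint closed cubes of radius $3r_s$, arranged in a row. We call them \emph{candidates}.

Mark one point in each new block. Each $\Pi_s$ contains a bounded number of marked points. It meets a bounded number of other boxes $\Pi_c$, all with $r_c$ comparable to $r_s$. These bounds depend on $M$, but not on $H$ or $b$. A candidate for such a $c$ meets a bounded number of candidates for $s$.

Consequently, if $H$ is large in terms of $M$, we can greedily give every new block a candidate of its reservoir, called its \emph{slot}. The slots are disjoint and miss the images under $\sigma$ of the marked points. Fix such an $H$, and then fix $b\ge\max\{b_0,H,10\}$.

\smallskip
\emph{Step 3: standard position.} We work in $\hat Y_a$ with the map $h'\circ\sigma^{-1}$. The target chart of a new block is a similarity with ratio at most $1.1\,r_s/(10b)\le\frac12$. The copy of $\hat Y_{10b}$ with this ratio has radius less than $3r_s$, since $H\le b$. It therefore fits in the slot.

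By the disc theorem, applied in disjoint neighbourhoods of the new blocks, move each of them into a tiny cube around its marked point. The tiny cubes, the slots and the refined block are disjoint closed cubes. Hence each tiny cube can be joined to its slot by a path with a bounded number of steps which avoids all the other cubes.

Apply the disc theorem in a connected neighbourhood of the tiny cube, the path and the slot. It turns the embedding of the block into a similarity with the required ratio, composed with a reflection if the orientation demands it. The other blocks are not moved. By Lemma \ref{colour} these moves combine to a homeomorphism which, in the coordinates of $Y_a$, has finite type and moves points by a bounded number of steps.

Let $F_a$ be $h'\circ\sigma^{-1}$ composed with the inverse of this homeomorphism. It is locally Lipschitz with a uniform constant, and $|F_a-W_a|\le C\,d(\cdot,\partial\hat Y_a)$. So it extends by $W_a$ to the boundary and is Lipschitz on the convex set $\hat Y_a$. Properties (a) and (b) follow from the construction. For (c), choose $s$ by \eqref{cover} for the point $\sigma^{-1}(z)$. The back of any new block of $s$ is mapped onto a cube containing $R_s$, and it lies within a bounded number of steps of that point.
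\end{proof}

\section{Primal space characterizations of level sets}

In this section $E$ satisfies the John condition with constant $\kappa$. We put $U=\R^n\setminus E$ and $\delta=d(\cdot,E)$. We first construct a map on which Proposition \ref{refine} can act.

\begin{lemma}\label{start}
Let $g:\R^n\to\R^n$ have a sufficiently small Lipschitz constant. There is a Lipschitz map $f_1:\R^n\to\R^n$ with $f_1=g$ on $E$ and the following properties.
\begin{enumerate}[(a)]
\item On $U$ it is a nondegenerate PL map of finite type. It has a family of disjoint supplied blocks of finite type with a fixed $a\ge100$. Its Jacobian has constant sign outside their backs.
\item For $z\in E$, $t>0$ and $|v|=1$, there is a point $z'$ in one of the backs with $f_1(z')=g(z)+tv$ and $|z'-z|\le Ct$.
\item If $g=0$, then $f_1$ has no zeros in $U$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\Lambda=100/\kappa$. We write $o(1)$ for quantities that tend to zero, uniformly in the cubes and points considered, as $\eta$ and the Lipschitz constant of $g$ tend to zero. Both are fixed small at the end. Let $\mathbf e_1$ be the first coordinate vector.

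\smallskip
\emph{Step 1: a map with plain blocks.} Subdivide the Whitney cubes of $U$ into simplices in the usual way, by coning from the centres of faces. At each vertex choose a value within $\rho_Q$ of $g+\delta\mathbf e_1$, where $Q$ is a smallest cube containing the vertex. Take it in the lattice $2^{-j}\rho_Q\mathbb Z^n$, with $j$ fixed and large. Each choice has to avoid only a bounded number of hyperplanes in order that the simplexwise affine interpolant $h_1$ be nondegenerate. This interpolant has finite type.

Let $S\subset Q$ be a simplex on which $h_1$ reverses orientation. Choose a smaller homothetic simplex $S'\subset\inte S$ and a cube $R$ of radius $C\rho_Q$ such that $h_1(S)\subset\frac12R$. Redefine the map on $S\setminus\inte S'$ as a PL homeomorphism onto $R\setminus\inte h_1(S)$ which extends $h_1|_{\partial S}$. This homeomorphism preserves orientation, because it fills the other side of $h_1(\partial S)$. Extend it over $S'$ by a PL homeomorphism onto $R$. Then $S'$ is the back of a plain block with $a=10$, whose target chart is a similarity taking $B_{10}$ onto $R$.

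The resulting map $h$ has finite type. It has positive Jacobian on the complement $X^+$ of these backs in $U$, and
\begin{equation}\label{near}
|h-g-\delta\mathbf e_1|\le o(1)\,\delta .
\end{equation}

\smallskip
\emph{Step 2: reservoirs.} Consider two shells with opposite radial channels removed:
\[
\Omega^\pm=\{\Lambda^{-1}\le|y|\le\Lambda\}\setminus\{y:\ \pm y_2>2|y_j|\ \text{ for all }j\ne2\}.
\]
Each is a PL ball, so by the disc theorem it is the image of $B_{10}$ under a chart. For a Whitney cube $Q$, let $y_Q$ and $d_Q$ be $g(x_Q)$ and $\delta(x_Q)$ rounded to $\rho_Q\mathbb Z^n$ and $\rho_Q\mathbb Z$. Attach to $Q$ the two reservoirs
\[
R_Q^\pm=y_Q+d_Q\Omega^\pm .
\]
For their arcs take a very short arc of regular points at some $z_Q\in Q\cap X^+$. Choose it so that its image misses the boundaries of all nearby reservoirs and the images of all nearby folds. These data have finite type.

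Condition (L1) holds for a fold point in $Q$, with the reservoir $R_Q^+$ and a path in $Q$ avoiding the backs. Indeed, $h(Q)$ lies within $o(1)d_Q$ of $y_Q+d_Q\mathbf e_1$.

To check (L2), use the target coordinates $(y-y_Q)/d_Q$. In them the given reservoir is $\Omega^\pm$. Let $y$ be a point of its boundary. If $|y|\ge1$, follow a curve \eqref{john} from $z_Q$ until $\delta$ first equals $4\delta(z_Q)$. If $|y|<1$, move from $z_Q$ straight towards a nearest point of $E$ until $\delta=\delta(z_Q)/4$.

Let $Q'$ contain the end point. Continue the path inside $Q'$ to $z_{Q'}$, and push it off the backs inside the simplices it meets. The path has diameter at most $5d_Q/\kappa$, and $\kappa d_Q/8\le\delta\le5d_Q$ along it. So it involves a bounded number of steps. By \eqref{near}, its image lies within $o(1)$ of the segment $[\kappa/8,5]\,\mathbf e_1$.

Up to an error $o(1)$, the reservoirs of $Q'$ are $4\Omega^\pm$ in the first case and $\frac14\Omega^\pm$ in the second. In both cases they contain the image of the path in their interior.

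Choose a closed half-space $\{y_2\ge0\}$ or $\{y_2\le0\}$ containing $y$. Let $s$ be the reservoir of $Q'$ whose channel is on the opposite side. The unit sphere in the chosen half-space, with the channel of the given reservoir removed, is connected because $n\ge3$. Go from $h(z_Q)$ to $\mathbf e_1$, then along this set to $y/|y|$, and then radially to $y$. This path lies in the given reservoir. Up to $o(1)$, its radii lie in $[1,\Lambda]$ in the first case and in $[\Lambda^{-1},1]$ in the second. Hence it also lies in $\inte R_s$, and (L2) holds.

\smallskip
\emph{Step 3.} Apply Proposition \ref{supply} with a fixed $b\ge10$. Let $f_1$ be the resulting map on $U$, and put $f_1=g$ on $E$. Then (a) holds. The map is locally Lipschitz on $U$ with a uniform constant, and $|f_1-g|\le C\delta$. If a segment $[x,x']$ meets $E$, then $\delta(x),\delta(x')\le|x-x'|$. Hence $f_1$ is Lipschitz on $\R^n$.

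For (b), follow a curve \eqref{john} from $z$ until $\delta=t$, and let $Q$ contain the point reached. That point is within $t/\kappa$ of $z$. The vector $(g(z)+tv-y_Q)/d_Q$ has norm $1+o(1)$, so it lies in $\Omega^+$ or in $\Omega^-$. The back of a block of the corresponding reservoir contains the required $z'$.

If $g=0$, then all $y_Q$ vanish. For small $\varepsilon$ neither $h(U)$ nor the enlarged reservoirs contain $0$. This gives (c).
\end{proof}

\begin{theorem}\label{ext}
Let $E\subset\R^n$ satisfy the John condition. Then every Lipschitz map $g:E\to\R^n$ extends to a Lipschitz quotient $f:\R^n\to\R^n$. For $g=0$ the extension can be chosen with $f^{-1}(0)=E$.
\end{theorem}

\begin{proof}
Extend $g$ coordinatewise to a Lipschitz map on $\R^n$. After multiplying it by a small constant, we may apply Lemma \ref{start}. Compose the embeddings of the blocks of $f_1$ with $\sigma^{-1}$, and call the results \emph{blocks of level} $1$. They satisfy $f_1\circ e=\psi\circ W_a$.

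Suppose that $f_k$ and its blocks of level $k$ have been defined. On each such block replace $f_k=\psi\circ W_a\circ e^{-1}$ by $\psi\circ F_a\circ e^{-1}$. This defines $f_{k+1}$. The standard blocks of $F_a$, transported by $e$ and $\psi$, are the blocks of level $k+1$.

The charts of any block are charts of level $1$ composed with two similarities of equal ratio. So each block of level $k$ has a \emph{unit} $\rho$ such that $e/\rho$ and $\psi/\rho$ are bi-Lipschitz with a constant independent of the block and of $k$. Moreover, $\rho\le C2^{-k}\delta$ on the block. The back of a block is never changed afterwards.

Replacing a $C$-Lipschitz map on a closed set by another one with the same boundary values gives a $C$-Lipschitz map, as one sees by splitting segments. Doing this on one block at a time and passing to the limit, we find that the maps $f_k$ are uniformly Lipschitz. Every point of $\hat Y_a$ is within $H$ of the set $B_a\cup\partial\hat Y_a$, on which $F_a=W_a$. Hence $|f_{k+1}-f_k|\le C2^{-k}\delta$. Thus $f_k$ converges locally uniformly to a Lipschitz extension $f$ of $g$.

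By Proposition \ref{refine}(a), the image under $f$ of a block of level $1$ lies in its image under $f_1$. Therefore $f(U)\subset f_1(U)$, and $f^{-1}(0)=E$ when $g=0$.

It remains to prove \eqref{reg}. We claim that there is $C_0$, independent of $k$, with the following property. For each $z$ and each unit vector $v$ there are $t>0$ and $z'$ with
\begin{equation}\label{move}
f_k(z')=f_k(z)+tv,\qquad|z'-z|\le C_0t .
\end{equation}
Here $t$ can be taken arbitrarily small, unless $z$ lies on the fold of a block of level $k$. In that case one can take $t\le C\rho$, where $\rho$ is the unit of the block. There are four cases.

\begin{enumerate}
\item Let $z\in E$. The claim follows from Lemma \ref{start}(b), since backs are not changed.

\item Let $z$ lie on the fold of a block of level $k$. A nearby patch sheet of this block covers a ball about $f_k(z)$ with radius comparable to $\rho$. That sheet lies within $C\rho$ of $z$.

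\item Let $z$ lie on the boundary of a block of level $j<k$. The map $f_j$ satisfies \eqref{open} at $z$. So for small $t$ there is $z_t$ with $f_j(z_t)=f_j(z)+tv$ and $|z_t-z|\le Ct$. Note that $f_k(z)=f_j(z)$. If $z_t$ is not in the interior of the block, then $f_k(z_t)=f_j(z_t)$ by local finiteness, and we take $z'=z_t$. Otherwise Proposition \ref{refine}(c) gives a point $z'$, in the back of a block of level $j+1$, with
\[
f_k(z')=f_j(z_t),\qquad|z'-z_t|\le C|z_t-z|.
\]

\item In all remaining cases, $f_k$ coincides near $z$ with $f_1$ or with a transported map $F_a$, and $z$ is not on a fold of that map. Then \eqref{open} applies.
\end{enumerate}

Now fix $x$ and $y$. Let $z_k$ minimize the function
\[
z\mapsto|f_k(z)-y|+\frac{|z-x|}{2C_0}.
\]
Comparison with $z=x$ gives $|z_k-x|\le2C_0|f_k(x)-y|$. In particular, the sequence $z_k$ is bounded.

Suppose $f_k(z_k)\ne y$, and let $v$ point from $f_k(z_k)$ to $y$. A move \eqref{move} with $t\le|f_k(z_k)-y|$ would decrease the minimized function by at least $t/2$. So no such move exists. By the claim, $z_k$ lies on a fold of level $k$ and
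\[
|f_k(z_k)-y|\le C2^{-k}\delta(z_k).
\]
Thus $f_k(z_k)\to y$. Any cluster point $z$ of the sequence satisfies $f(z)=y$ and $|z-x|\le2C_0|f(x)-y|$.
\end{proof}

\begin{theorem}\label{main}
Let $3\le m\le n$ and let $E\subset\R^n$ be nonempty and closed. The following are equivalent.
\begin{enumerate}[(a)]
\item $E$ is a level set of a Lipschitz quotient from $\R^n$ to $\R^m$.
\item Every Lipschitz map from $E$ to $\R^m$ extends to a Lipschitz quotient from $\R^n$ to $\R^m$.
\item There is a Lipschitz function $u\ge0$, vanishing on $E$, with $|\nabla(-u)|\ge1$ on $\R^n$.
\item $E$ satisfies the John condition.
\end{enumerate}
The equivalence of (b), (c) and (d) also holds for $m=1,2$.
\end{theorem}

\begin{proof}
Each of (a) and (b) implies (c), and (c) implies (d), by Proposition \ref{nec}. Assume (d). Compositions of Lipschitz quotients are Lipschitz quotients. So (b) follows from Theorem \ref{ext} by regarding $\R^m$ as a subspace of $\R^n$ and projecting onto it.

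For (a) it is now enough to find, for each $j\ge3$, a Lipschitz quotient $\R^{j+1}\to\R^j$ vanishing only at the origin. Consider the cone over the Hopf map,
\[
\mathbb C^2\ni(z_1,z_2)\mapsto\frac{(2z_1\bar z_2,\ |z_1|^2-|z_2|^2)}{\sqrt{|z_1|^2+|z_2|^2}}\in\R^3,
\]
where $|z_i|$ is the modulus. It is positively homogeneous, surjective, preserves the Euclidean norm, and is a submersion off the origin. Hence it is a Lipschitz quotient. Take its product with the identity of $\R^{j-3}$.
\end{proof}

\section{Transversal intersections: consequences and related notions}

The local form of Theorem \ref{main} answers the question from the introduction.

\begin{corollary}\label{local}
Let $3\le m\le n$, let $E\subset\R^n$ be closed and let $\bar x\in E$. The following are equivalent.
\begin{enumerate}[(a)]
\item There is a Lipschitz map $f:\R^n\to\R^m$ such that $\gr f$ and $\R^n\times\{0\}$ are transversal at $(\bar x,0)$, and their intersection coincides with $E\times\{0\}$ near this point.
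\item There are $\kappa\in(0,1]$ and $r>0$ such that every $x$ with $|x-\bar x|\le r$ is the initial point of a $1$-Lipschitz curve satisfying \eqref{john} for $0\le t\le r$.
\end{enumerate}
\end{corollary}

\begin{proof}
Under (a), the map $f$ is metrically regular at $\bar x$ by Proposition \ref{graph}. The proof of Proposition \ref{nec} then applies in a neighbourhood of $\bar x$ and gives (b).

Assume (b). Put $r_0=\kappa r/10$ and $E'=\{x\in E:|x-\bar x|\le r_0\}$. From a point with $|x-\bar x|\ge2r_0$, move radially away from $\bar x$. From any other point, follow the given curve until its distance from $\bar x$ is $2r_0$, which happens by the time $2r_0/\kappa$, and then move radially. This shows that $E'$ satisfies the John condition with constant $\kappa/2$. Apply Theorem \ref{main} to $E'$, and then Proposition \ref{graph}.
\end{proof}

\begin{remark}
None of the weaker properties in the hierarchy of \cite{ABR} restricts the intersection at all. For any nonempty closed $E$, put $f=d(\cdot,E)\mathbf e_1$, and use the sum of the norms on $\R^n\times\R^m$. The distance between $(x,f(x))$ and $(z,0)$ is $|x-z|+d(x,E)$. If $x\ne z$, it decreases at unit rate as $z$ moves towards $x$. If $x=z\notin E$, it does so as both points move towards $E$. By the slope characterization in \cite{ABR}, the two sets are tangentially transversal at every common point. They are therefore also intrinsically transversal and subtransversal there.
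\end{remark}

\begin{example}
A hyperplane satisfies the John condition, as does the graph of any Lipschitz function on $\R^{n-1}$. So for $n\ge3$ a Lipschitz quotient of $\R^n$ onto itself can have a hyperplane as a level set. It can also have arbitrary Lipschitz values on a hyperplane. Thus Cs\"ornyei's phenomenon occurs in equal dimensions. The discreteness conjecture of \cite{BJLPS} fails even if ``discrete'' is weakened to ``totally disconnected'', and the differentiability assumption in \cite{Fusek} cannot be dropped.

The $n$-th power of a self-similar middle-interval Cantor set also satisfies the John condition. One escapes through the gaps, passing the centres of successively larger construction cubes. These sets have Hausdorff dimension arbitrarily close to $n$. On the other hand, a sphere, a pair of parallel hyperplanes and the lattice $\mathbb Z^n$ violate the condition. No Lipschitz quotient is constant on any of them.
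\end{example}

\begin{remark}
The assumption $m\ge3$ in Theorem \ref{main}(a) is necessary, since for $m\le2<n$ a point is not a level set. For $m=1$ a level set separates $\R^n$. For $m=2$, suppose $f^{-1}(0)=\{0\}$. Then \eqref{reg} shows that the preimage of the unit circle is compact. As $\R^n\setminus\{0\}$ is simply connected, $f$ has a continuous argument there. This argument attains a maximum on the preimage of the circle, which contradicts the openness of $f$. Finally, the theorem fails for $n=m=2$, where level sets are finite \cite{JLPS}.
\end{remark}

\end{document}
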